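# A characterization of single commutators in quasi-Banach operator ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $I,J$ be quasi-Banach ideals of Hilbert space operators, not both equal to $B(H)$. We determine exactly which operators have the form $AB-BA$ with $A\in I$ and $B\in J$. The criterion is explicit and depends only on the product $IJ$. In particular, we characterize the commutators of two Hilbert–Schmidt operators. We also show that every finite sum of $(I,J)$-commutators is a sum of two. Finally, a trace-class commutator has trace zero whenever $s_n(A)s_n(B)=o(n^{-1}\log\log n)$, and this rate is sharp.

## 1. Introduction

Let $H$ be a separable infinite-dimensional complex Hilbert space. For two-sided ideals $I,J$ of $B(H)$, let $[I,J]_r$ be the set of sums of $r$ commutators $[A,B]$ with $A\in I$, $B\in J$. Put $[I,J]=\bigcup_r[I,J]_r$. We write $S_p$ for the Schatten classes and $s_n(X)=\inf\{\|X-F\|:\operatorname{rank}F<n\}$.

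Beltiţă, Patnaik and Weiss [BPW1] study operator ideals as Lie algebras and ask how much finite-dimensional structure theory survives. In finite dimensions, Cartan subalgebras and root decompositions are used to write an element as a single bracket. In [BPW1, §6] they ask for an infinite-dimensional version of the decomposition used for that purpose in [BPW2]. The underlying commutator problem goes back to Pearcy and Topping [PT]:

> Which operators belong to $[I,J]_1$?

### Previous results

Brown and Pearcy [BP] settled the case $I=J=B(H)$.

The linear span $[I,J]$ is understood through work of Weiss [W], Anderson [A2], Kalton [K1, K2], and Dykema, Figiel, Weiss and Wodzicki [DFWW]. The last paper shows that a self-adjoint compact $T\in IJ$ lies in $[I,J]$ exactly when the Cesàro means of its eigenvalues define an operator in $IJ$. It also shows that four commutators suffice, and three if $J=B(H)$.

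For single commutators the following was known.

* Anderson [A1] wrote every compact operator with an infinite-dimensional reducing null space as a commutator of compact operators. Further classes appear in [BPW2, DK, LPPW].
* L. G. Brown [Br] proved that a finite-rank element of $[S_p,S_q]_1$ has trace zero if $1/p+1/q\ge1/2$. Versions of these two results for general ideals are in [DFWW, §7].
* Liu [L] proved that every compact operator is a commutator of compact operators.
* Liu and Yang [LY] proved that $[S_p,S_q]_1=S_r$ when $1/r=1/p+1/q<1/2$, with norm estimates.

To our knowledge, no description of $[S_p,S_q]_1$ was known for $r\le2$, even for $p=q=2$, and none was known for general quasi-Banach ideals.

### New results

A sequence $\beta$ is *doubling* if it is positive and nonincreasing and $\sup_n\beta_n/\beta_{2n}<\infty$. It defines the ideal $\langle\beta\rangle=\{X:s_n(X)=O(\beta_n)\}$. An ideal is *doubling* if it is a union of such ideals. Every nonzero quasi-Banach ideal is doubling, including $K(H)$ and $B(H)$, and so is every product of two doubling ideals (§2).

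Let $T=\sum_i s_i\langle\cdot,x_i\rangle y_i$ be a Schmidt expansion of a compact operator, and let $T_j$ be the sum of its first $j$ terms. Put

$$\mu_j=\frac1j\operatorname{Tr}T_j,\qquad \ell_j=\log\Big(e+\frac{|\mu_j|}{s_{j+1}}\Big),$$

with $\ell_j=\infty$ if $s_{j+1}=0$. For normal $T$ one may take $\mu_j$ to be the Cesàro means of the eigenvalues. Define the diagonal operator

$$\Lambda(T)=\operatorname{diag}\Big(\frac{|\mu_j|}{\sqrt k}\ :\ j\ge1,\ \ 1\le k\le\ell_j^2\Big).$$

We say that $T$ satisfies $(*_\beta)$ if $T\in\langle\beta\rangle$ and there is a constant $C$ such that

$$|\operatorname{Tr}F|\le Cj\big(m\beta_{jm^2}+e^m\|T-F\|\big)$$

for all integers $j,m\ge1$ and all $F$ of rank at most $j$.

**Theorem A.** *Let $I,J$ be ideals whose product is doubling and different from $B(H)$. For a compact operator $T$ the following are equivalent.*

1. *$T=AB-BA$ for some $A\in I$, $B\in J$.*
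2. *$T$ satisfies $(*_\beta)$ for some doubling $\beta$ with $\langle\beta\rangle\subset IJ$.*
3. *$T\in IJ$ and $\Lambda(T)\in IJ$.*

The entries of $\Lambda(T)$ with $k=1$ correspond to the condition of [DFWW]. The other entries are the extra cost of using only one commutator.

**Corollary B.** *Let $0<p,q<\infty$ and $1/r=1/p+1/q$. An operator $T\in S_r$ lies in $[S_p,S_q]_1$ exactly under the following condition, where $0\cdot\infty=0$.*

| Range | Condition |
|---|---|
| $r>2$ | none |
| $r=2$ | $\sum_j\lvert\mu_j\rvert^2\log(1+\ell_j)<\infty$ |
| $1\le r<2$ | $\sum_j\lvert\mu_j\rvert^r\ell_j^{2-r}<\infty$ |
| $r<1$ | $\operatorname{Tr}T=0$ |

*In particular, $T$ is a commutator of two Hilbert–Schmidt operators if and only if $T\in S_1$ and $\sum_j|\mu_j|\log(e+|\mu_j|/s_{j+1})<\infty$.*

**Corollary C.** *Under the hypotheses of Theorem A, $[I,J]=[I,J]_2$.*

**Corollary D.** *If $[A,B]$ is trace class and $s_n(A)s_n(B)=o(n^{-1}\log\log n)$, then $\operatorname{Tr}[A,B]=0$. On the other hand, there are $A,B$ with $s_n(A),s_n(B)=O\big((n^{-1}\log\log n)^{1/2}\big)$ whose commutator is positive, injective and trace class.*

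The case $I=J=K(H)$ of Theorem A is Liu's theorem, and the first row of Corollary B is due to Liu and Yang. We do not recover their norm estimates, and we do not treat non-doubling products.

Theorem A shows that faster decay can make an operator harder to represent:

| $T$ | $T\in[I,J]_1$ if and only if $IJ$ contains |
|---|---|
| $\operatorname{diag}(j^{-\alpha})$, $\alpha>1$ | $\operatorname{diag}(n^{-1}\log(n+1))$ |
| $\operatorname{diag}(2^{-j})$ | $\operatorname{diag}(n^{-2/3})$ |
| a rank-one projection | $\operatorname{diag}(n^{-1/2})$ |

### Method

Section 3 proves necessity by amplifying the determinant of a multiplicative commutator. Such determinants go back to Pincus and Helton–Howe [HH]. Determinant and subharmonicity estimates were applied to commutator spaces by Kalton [K2].

Section 4 builds a commutator from an invertible operator power series, on a two-dimensional array in the spirit of [A1]. Section 5 constructs the series using Weiss's staircase forms [W] and Whitehead's lemma. Section 6 removes an auxiliary null summand. It follows the scheme of compression, trace adjustment and resolvent points in [L, LY].

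## 2. Preliminaries

Constants $C,\gamma$ may change from line to line. They depend on the fixed data, never on running indices. Ideals are transferred to other separable Hilbert spaces through singular values. For real $x\ge1$ put $\beta(x)=\beta_{\lceil x\rceil}$. A doubling sequence satisfies

$$\beta(x)\le C(y/x)^\gamma\beta(y)\qquad(1\le x\le y).\tag{2.1}$$

We use the standard singular value inequalities [GK]. In particular,

$$\Delta_k(X):=s_1(X)\cdots s_k(X)=\|\wedge^kX\|$$

is submultiplicative. Also, $X$ is the sum of an operator of rank less than $n$ and one of norm $s_n(X)$. Recall that $X\in IJ$ if and only if $s_n(X)\le s_n(A)s_n(B)$ for some $A\in I$, $B\in J$ and all $n$.

Let $X\ne0$ belong to a quasi-Banach ideal. The quasi-norm of $\operatorname{diag}(s_{\lceil n/2^i\rceil}(X))_n$ grows at most exponentially in $i$. So for small $\varepsilon>0$, the sequence $\beta_n=\sum_{i\ge0}\varepsilon^is_{\lceil n/2^i\rceil}(X)$ defines an element of the ideal. It dominates $s(X)$, and $\beta_{2n}\ge\varepsilon\beta_n$. Hence nonzero quasi-Banach ideals are doubling. Products of doubling ideals are doubling because products of doubling sequences are.

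**Lemma 2.1.** *Let $\beta$ be doubling.*

*(a) If $A,B\ne0$ and $s(A)s(B)\le\beta$, there are doubling $a\ge s(A)$ and $b\ge s(B)$ with $ab\le\beta$.*

*(b) If $\langle\beta\rangle\subset IJ$, there are doubling $a,b$ with $\langle a\rangle\subset I$, $\langle b\rangle\subset J$ and $ab\ge\beta$.*

*Proof.* Let $\beta_n\le D\beta_{2n}$. For (a), put $a_n=\sup_{i\ge0}D^{-i}s_{\lceil n/2^i\rceil}(A)$. For (b), choose $A\in I$, $B\in J$ with $s(A)s(B)\ge\beta$ and put $a_n=\inf_{i\ge0}D^is_{2^in}(A)$. Define $b$ likewise from $B$. These sequences are nonincreasing, with $a_n\le Da_{2n}$ and $b_n\le Db_{2n}$.

Multiply the $i$th term defining $a_n$ by the $i'$th term defining $b_n$, and let $k=\max(i,i')$. In (a) the result is at most $D^{-k}\beta_{\lceil n/2^k\rceil}\le\beta_n$. In (b) it is at least $D^k\beta_{2^kn}\ge\beta_n$. ∎

**Lemma 2.2.** *Let $s_n(A)\le1$ and $\Pi=\prod_{i\le n}(1+s_i(A))$. There is a function $\nu\ge0$ on the circle $|z|=1/2$, with mean at most $\log\Pi$, such that wherever $\nu(z)<\infty$ the operator $1+zA$ is invertible and*

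$$\Delta_k\big((1+zA)^{-1}\big)\le2^ke^{\nu(z)}\qquad(k\ge1).$$

*Proof.* Write $A=A_0+A_1$ with $A_0=A\,\mathbf 1_{(1,\infty)}(|A|)$. Then $\operatorname{rank}A_0<n$ and $\|A_1\|\le1$. We have $1+zA=(1+G)(1+zA_1)$, where $G=zA_0(1+zA_1)^{-1}$ satisfies $s_i(G)\le s_i(A)$ on the circle.

The function $f(z)=\det(1+G)$ is holomorphic for $|z|<1$, and $f(0)=1$. Put $\nu=\log(\Pi/|f|)$. Jensen's inequality bounds its mean by $\log\Pi$.

The operator $1+G$ is the direct sum of a finite matrix and an identity. The singular values of this matrix have product $|f|$, and those exceeding $1$ have product at most $\Pi$. So $\nu\ge0$, and the reciprocals of the remaining singular values have product at most $e^\nu$. Finally $\|(1+zA_1)^{-1}\|\le2$. ∎

## 3. The obstruction

**Proposition 3.1.** *If $a,b$ are doubling, $s(A)\le a$ and $s(B)\le b$, then $T=[A,B]$ satisfies $(*_{ab})$.*

*Proof.* Clearly $T\in\langle ab\rangle$. It suffices to prove the inequality when $m$ is a power of two, with $e^{cm}$ in place of $e^m$ for some constant $c\ge1$. For general $m$, apply that version to the largest power of two not exceeding $\max(1,m/c)$ and use (2.1).

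Fix $j,m,F$ and put $n=jm^2$. Divide $A$ by $a_n$, $B$ by $b_n$, and $T,F$ by $a_nb_n$. Then $s_n(A),s_n(B)\le1$. By (2.1) and $k!\ge(k/e)^k$,

$$\prod_{i\le k}(1+s_i(A))\le\big(C(n/k)^\gamma\big)^k\qquad(k\le n),\tag{3.1}$$

and likewise for $B$. With $R=T-F$, we must show that $|\operatorname{Tr}F|\le Cj(m+e^{cm}\|R\|)$.

Write $A=A_0+A_1$ and $B=B_0+B_1$ as in Lemma 2.2. Then

$$[A_1,B_1]=R+F_1,\qquad F_1=F-[A_0,B]-[A_1,B_0].$$

Here $\operatorname{rank}F_1\le5n$ and $\operatorname{Tr}F_1=\operatorname{Tr}F$, so $|\operatorname{Tr}F|\le5n(2+\|R\|)$. Let $c_0$ be a large constant. The last bound suffices, with $c=c_0+1$, if $\|R\|>e^{-c_0m}$. We therefore assume $\|R\|\le e^{-c_0m}$ and prove that $|\operatorname{Tr}F|\le Cn/m$.

**Step 1: a determinant.** Write $\{X,Y\}=XYX^{-1}Y^{-1}=1+[X,Y]X^{-1}Y^{-1}$. For $|z|\le1/2$ put

$$U=1+zA,\qquad V=1+zB,\qquad U_1=1+zA_1,\qquad V_1=1+zB_1,$$

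$$Z=1+z^2RU_1^{-1}V_1^{-1}.$$

Then $\|U_1^{\pm1}\|,\|V_1^{\pm1}\|\le2$ and $\|Z-1\|\le e^{-c_0m}$. The function

$$d(z)=\det\big(\{U_1,V_1\}Z^{-1}\big)=\det\big(1+z^2F_1U_1^{-1}V_1^{-1}Z^{-1}\big)$$

is holomorphic and zero-free near $|z|\le1/2$, and $d(z)=1+z^2\operatorname{Tr}F+O(z^3)$. On the circle $|z|=1/2$, the harmonic function $\log|d|$ has mean zero and second Fourier coefficient $\operatorname{Tr}F/8$. Hence

$$|\operatorname{Tr}F|\le16\operatorname*{mean}_{|z|=1/2}\log^+|d(z)|.\tag{3.2}$$

Let $\nu$ be the sum of the functions given by Lemma 2.2 for $A$ and $B$. By (3.1) its mean is at most $Cn$. Fix $z$ on the circle with $\nu=\nu(z)<\infty$.

**Step 2: amplification.** In any group,

$$\{xx',y\}=x\{x',y\}x^{-1}\{x,y\},\qquad\{x,yy'\}=\{x,y\}y\{x,y'\}y^{-1}.$$

So $\{U_1^m,V_1^m\}$ is a product of $m^2$ conjugates of $\{U_1,V_1\}$ by words of length at most $2m$ in $U_1,V_1$. Let $Z_m$ be the same product with $Z$ in place of $\{U_1,V_1\}$. For large $c_0$,

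$$\|Z_m^{-1}\|\le(1+2\cdot16^me^{-c_0m})^{m^2}\le1+e^{-m}.$$

Let $\mathcal G$ be the group of invertible finite-rank perturbations of $1$. The determinant is a homomorphism on $\mathcal G$, invariant under conjugation by all invertible operators. Thus $\mathcal G$ is central in $GL(H)$ modulo $\ker\det$. Since $UU_1^{-1},VV_1^{-1}\in\mathcal G$, the operator $W=\{U^m,V^m\}$ equals $\{U_1^m,V_1^m\}$ modulo $\ker\det$. Therefore

$$\det(WZ_m^{-1})=d(z)^{m^2}.\tag{3.3}$$

Replacing factors one at a time shows that $\operatorname{rank}(W-Z_m)\le4mn+5m^2n\le9m^2n$.

**Step 3: $W-1$ has few significant singular values.** Let $h<m$ be a power of two. Apply $s_k(U^h)\le\Delta_k(U)^{h/k}$ and (3.1) with $k=\lceil n(h/m)^3\rceil$. This shows that $U^h$ is the sum of an operator of rank at most $n(h/m)^3$ and one of norm at most

$$M_h=\big(C(m/h)^{3\gamma}\big)^h.$$

The same holds for $V^h$. Summing over these $h$ gives $\sum_h\log(4M_h^2)\le Cm$.

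Put $E_h=[U^h,V^h]$. By the Leibniz rule, $E_{2h}$ is a sum of four terms, each a product of $E_h$, $U^h$ and $V^h$ in some order. Consequently $E_h$ is within $\varepsilon_h$ of an operator of rank at most $r_h$, where $r_1=j$, $\varepsilon_1=e^{-c_0m}$, and

$$r_{2h}=4r_h+8n(h/m)^3,\qquad\varepsilon_{2h}=4M_h^2\varepsilon_h.$$

Since $r_{2h}/(2h)^2=r_h/h^2+2nh/m^3$, we get $r_m\le3n$. Also $\varepsilon_m\le e^{(C-c_0)m}$.

For $k=\lfloor\nu\rfloor+1$, Lemma 2.2 gives $s_k(U^{-m}V^{-m})\le(4e)^m$. Now $W-1=E_mU^{-m}V^{-m}$. So, for large $c_0$,

$$s_r(W-1)\le e^{-m},\qquad\text{where }r=3n+k.$$

**Step 4: conclusion.** If $\operatorname{rank}G\le\rho$, then $|\det(1+G)|\le\Delta_\rho(1+G)$. To see this, restrict to a $\rho$-dimensional subspace containing the range of $G$. With $\rho=r+9m^2n$, formula (3.3) gives

$$|d(z)|^{m^2}\le\Delta_r(W)(1+e^{-m})^{2\rho}.$$

Submultiplicativity, (3.1) and Lemma 2.2 give $\log\Delta_r(W)\le Cm(n+\nu)$. Hence $\log|d(z)|\le C(n+\nu(z))/m$. By (3.2), $|\operatorname{Tr}F|\le Cn/m$. ∎

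## 4. From power series to commutators

Fix doubling sequences $a,b$. In this section $H=\bigoplus_{g\ge0}H_g$, where the summands are finite-dimensional, possibly zero, with projections $P_g$.

Let $n(g,t)\ge1$ be defined for integers $g\ge0$, $t\ge1$ and be nondecreasing in $t$. Put $t_g(N)=\#\{t:n(g,t)\le N\}$. We assume:

* **(N1)** $n(g,2t)\le Cn(g,t)$, and $n(h,t)\le Cn(g,t)$ if $|g-h|=1$.
* **(N2)** $\sum_g(\dim H_g)\,t_g(N)^2\le CN$ for all $N\ge1$.

Write $a_{g,t}=a(n(g,t))$, $b_{g,t}=b(n(g,t))$ and $w(g,t)=a_{g,t}b_{g,t}$.

An operator $X$ is *banded* if $P_gXP_h=0$ for $|g-h|>C$. A formal series $\Phi=\sum_{k\ge0}\Phi_ku^k$ is *admissible* if its coefficients are bounded operators with a common bandwidth and

$$\|P_g\Phi_k\|\le(Cw(g,k))^k\qquad(g\ge0,\ k\ge1).$$

Suppose $|g-h|$ is bounded and $1\le t'\le t$. By (N1) and (2.1), $a_{h,t'}\le C(t/t')^\gamma a_{g,t}$, and likewise for $b$. Since $(t/t')^{t'}\le e^t$,

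$$a_{h,t'}^i\le C^ta_{g,t}^i,\qquad b_{h,t'}^i\le C^tb_{g,t}^i\qquad(0\le i\le t').\tag{4.1}$$

It follows that the admissible series form an algebra. This uses only (N1).

**Proposition 4.1.** *Suppose that $K$ is admissible, $K_0=1$, and both $\Theta=1+uTK$ and $\Theta^{-1}$ are admissible. Then $T\oplus0\in[\langle a\rangle,\langle b\rangle]_1$, where $0$ acts on $\ell^2$.*

*Proof.* Put $\Theta'=\Theta^{-1}$ and $K'=K\Theta'$. Then $\Theta_{k+1}=TK_k$ and $\Theta'_{k+1}=-TK'_k$.

**Step 1: an algebraic solution.** Let $H^\circ$ be the algebraic sum of the $H_g$. Let $\mathcal M$ be the algebraic sum of copies $e_{pq}H^\circ$ of $H^\circ$, for $p,q\ge0$. Define $A,B$ on $\mathcal M$ and $\pi:\mathcal M\to H^\circ$ by

$$\begin{aligned}Ae_{pq}&=e_{p+1,q},\\ Be_{pq}&=e_{p,q+1}-\mathbf 1_{p>q}\,e_{p-q-1,0}\Theta_{q+1},\\ \pi e_{pq}&=\mathbf 1_{p=q}K_p.\end{aligned}\tag{4.2}$$

With $\iota=e_{00}$, direct calculation gives $\pi\iota=1$, $e_{pq}=A^pB^q\iota$, and

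$$[A,B]=\iota T\pi.$$

Let $f_{pq}=B^qA^p\iota$, so that $f_{p0}=e_{p0}$ and $f_{0q}=e_{0q}$. Then

$$e_{pq}=\sum_{k\le\min(p,q)}f_{p-k,q-k}\Theta_k,\qquad f_{pq}=\sum_{k\le\min(p,q)}e_{p-k,q-k}\Theta'_k.\tag{4.3}$$

The first identity follows from (4.2) by induction on $q$, and the second follows from $\Theta\Theta'=1$. Using (4.3) and $[A,B^q]=\sum_{i<q}B^{q-1-i}\iota T\pi B^i$, we obtain

$$\begin{aligned}Bf_{pq}&=f_{p,q+1},\\ Af_{pq}&=f_{p+1,q}-\mathbf 1_{q>p}\,f_{0,q-p-1}\Theta'_{p+1},\\ \pi f_{pq}&=\mathbf 1_{p=q}K'_p.\end{aligned}\tag{4.4}$$

These formulas are symmetric under exchanging $(A,e,p,K,\Theta)$ with $(B,f,q,K',\Theta')$.

**Step 2: a weighted lift.** For a pair $(p,q)$ write $t=p+q+1$, and put

$$\omega_g(p,q)=a_{g,t}^pb_{g,t}^q,\qquad\|\xi\|_{pq}^2=\sum_g\omega_g(p,q)^2\|P_g\xi\|^2.$$

Monotonicity gives

$$\omega_g(p+1,q)\le a_{g,t}\,\omega_g(p,q),\qquad\omega_g(p,q+1)\le b_{g,t}\,\omega_g(p,q).\tag{4.5}$$

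By admissibility and (4.1), there is $C_0\ge1$ such that, for $\Phi\in\{K,K',\Theta,\Theta'\}$,

$$\|\Phi_k\xi\|_{p-k,q-k}\le C_0^t\|\xi\|_{pq}\qquad(k\le\min(p,q)).\tag{4.6}$$

Put $M=(2C_0)^3$. Let $\mathcal F^\circ$ be the orthogonal algebraic sum of the following copies of $H^\circ$:

* $\hat e_{pq}H^\circ$ for $p\le2q$, with $\|\hat e_{pq}\xi\|=M^p\|\xi\|_{pq}$;
* $\hat f_{pq}H^\circ$ for $q\le2p$, with $\|\hat f_{pq}\xi\|=M^q\|\xi\|_{pq}$.

Let $\mathcal F$ be its completion, and let $\phi:\mathcal F^\circ\to\mathcal M$ be the map that removes hats. Define

$$\hat A\hat e_{pq}=\begin{cases}\hat e_{p+1,q},&p<2q,\\ \sum_{k\le q}\hat f_{p+1-k,q-k}\Theta_k,&p=2q,\end{cases}$$

$$\hat B\hat e_{pq}=\hat e_{p,q+1}-\mathbf 1_{p>q}\,\hat f_{p-q-1,0}\Theta_{q+1},\qquad\hat\pi\hat e_{pq}=\mathbf 1_{p=q}K_p.$$

Use the symmetric definitions on the $\hat f_{pq}$. By (4.2)–(4.4),

$$\phi\hat A=A\phi,\qquad\phi\hat B=B\phi,\qquad\hat\pi=\pi\phi.\tag{4.7}$$

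**Step 3: singular values.** Let $D_a$ multiply the $H_g$-component of each summand with index $(p,q)$ by $a_{g,t}$. Define $D_b$ similarly. By (N2), the components with $n(g,t)\le N$ have total dimension at most $CN$. Hence $D_a\in\langle a\rangle$ and $D_b\in\langle b\rangle$.

We claim that $\hat AD_a^{-1}$, $\hat BD_b^{-1}$ and $\hat\pi$ are bounded. The terms that simply raise one index within the same family send distinct summands to distinct summands. By (4.5) they contribute norm at most $M$.

In every other term, the exponent of $M$ in the source exceeds that in the target by at least $(t-1)/3$. By (4.5) and (4.6), these terms have total norm at most $tC_0^{t+1}M^{-(t-1)/3}$ on any one summand. There are at most $2t$ summands for each $t$, so these bounds are summable. This proves the claim. Thus $\hat A\in\langle a\rangle$ and $\hat B\in\langle b\rangle$.

**Step 4: the quotient.** By (4.7), $\hat A,\hat B,\hat\pi$ descend to operators $\tilde A,\tilde B,\tilde\pi$ on the Hilbert space $\mathcal H=\mathcal F/\overline{\ker\phi}$. Passing to the quotient does not increase singular values. Let $\tilde\iota:H\to\mathcal H$ be induced by $\hat e_{00}$. Then $\tilde\pi\tilde\iota=1$ and $[\tilde A,\tilde B]=\tilde\iota T\tilde\pi$.

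The space $\mathcal H$ is the topological direct sum of $\tilde\iota H$ and $\ker\tilde\pi$. So this commutator is similar to $T\oplus0_{\ker\tilde\pi}$. Adding a null summand finishes the proof. ∎

## 5. Construction of the series

**Proposition 5.1.** *Let $a,b$ be doubling and $\beta=ab$. If a compact operator $T$ satisfies $(*_\beta)$, then $T\oplus0\in[\langle a\rangle,\langle b\rangle]_1$.*

*Proof.* First let $T$ have finite rank, and write $T=X\oplus0$ with $X$ acting on a finite-dimensional space $H_0$. If $\operatorname{Tr}X=0$, then $X$ is a commutator of matrices. Otherwise $(*_\beta)$ with $F=T$ gives $1/t\le C\beta(t^2)$. Then Proposition 4.1 applies with the single block $H_0$, $n(g,t)=t^2$ and $K=\sum_kX^ku^k/(k+1)!$, for which $\Theta=e^{uX}$.

Now let $T$ have infinite rank, with Schmidt vectors $x_i,y_i$.

**Step 1: a staircase form.** Put $E_{-1}=0$. Choose subspaces $E_g$ of dimension $10^{g+1}$ containing

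* $E_{g-1}+TE_{g-1}+T^*E_{g-1}$,
* the vectors $x_i,y_i$ for $i\le3\cdot10^g$, and
* the $g$th member of a fixed dense sequence in $H$.

We also write $E_g$ for the projection onto $E_g$. Put $H_g=E_g\ominus E_{g-1}$ and $\delta_g=s_{3\cdot10^g}(T)>0$. Then $T$ is block tridiagonal and $\|(1-E_g)T\|\le\delta_g$.

By counting dimensions, $\operatorname{span}\{x_i:i\le3\cdot10^g\}$ has a subspace $Z_g$ of dimension $10^g$ such that $Z_g$ and $TZ_g$ are orthogonal to $E_{g-1}$. Both then lie in $H_g$, and $T$ is bounded below by $\delta_g$ on $Z_g$.

Let $S_g:H\to Z_g$ be the contraction equal to $\delta_g(T|_{Z_g})^{-1}$ on $TZ_g$ and zero on its orthogonal complement. Put $Z=\bigoplus Z_g$ and $S=\sum S_g$. Then

$$ST|_Z=\delta:=\bigoplus_g\delta_g1_{Z_g}.\tag{5.1}$$

**Step 2: a decomposition of the identity.** Call $N$ *null* if $NTN=0$. A product $RQ$ is null whenever $QTR=0$. We claim that

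$$1=\kappa S+N_1+\dots+N_r,\qquad\kappa=\bigoplus_g\kappa_g1_{Z_g},\tag{5.2}$$

where the $N_i$ are bounded, banded and null, the scalars $\kappa_g$ are bounded, and

$$\tau_g:=10^{-g}\sum_{h\le g}10^h\delta_h\kappa_h\quad\text{equals}\quad10^{-g}\operatorname{Tr}(E_{g+2}T)\ \text{ for }g\ge3.\tag{5.3}$$

Split $H_{g+2}$ into $900$ orthogonal subspaces of dimension $10^g$. Let $v$ be an isometry from $Z_g$ onto one of them, and put $k=\delta_g^{-1}v^*Tv$. This is a contraction on $Z_g$. We have $v^*Tv=S_gTk$, and tridiagonality gives $v^*Tk=0$ and $S_gTv=0$. Hence

$$vv^*-kS_g=(v-k)(v^*+S_g)-vS_g+kv^*$$

is a sum of three null operators. The same identity handles $E_1$, using one partial isometry $v$ from $Z_3$ onto $E_1$.

Adding these identities expresses $1$ as $\sum_gk_gS_g$ plus null terms. Here $\sup\|k_g\|<\infty$, and $\sum_{h\le g}\delta_h\operatorname{Tr}k_h=\operatorname{Tr}(E_{g+2}T)$ for $g\ge3$. Put $\kappa_g=10^{-g}\operatorname{Tr}k_g$.

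A traceless Hermitian matrix $X$ is a sum of four square-zero matrices of norm at most $\|X\|$. To see this, order its eigenvalues so that their partial sums $c_i$ have modulus at most $\|X\|$. Then $X=\sum_ic_i(e_{ii}-e_{i+1,i+1})$. Separate even and odd $i$, and use that $\operatorname{diag}(c,-c)$ is unitarily equivalent to $c(e_{12}+e_{21})$.

Thus $k_g-\kappa_g$ is a sum of eight square-zero matrices $X$ with uniformly bounded norms. Each $XS_g$ is null, by (5.1).

Apart from the three terms coming from $E_1$, we now have a fixed number of uniformly bounded null terms for each $g$, all supported on $H_g\oplus H_{g+1}\oplus H_{g+2}$. Sum corresponding terms over each residue class of $g$ modulo $4$. By tridiagonality, these sums are again null. This proves (5.2) and (5.3).

**Step 3: the function $n(g,t)$.** Let $l_g$ be the least positive integer with $\beta(10^g)\le e^{l_g}\delta_g$, and put $L_g=\max(l_g,l_{g+1})$. Since $\beta$ is doubling, $\delta_g$ is nonincreasing and $T\in\langle\beta\rangle$,

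$$l_g\le l_{g+1}+C,\qquad\delta_g\le Ce^{-l_g}\beta(10^g)\le Ce^{-l_g/2}\beta(10^gl_g^2).\tag{5.4}$$

Apply $(*_\beta)$ to $F=E_{g+2}T$, for which $\|T-F\|\le\delta_{g+1}$. By (5.3) and (5.4),

$$|\tau_g|\le Cm\,\beta(10^gm^2)\tag{5.5}$$

for $g\ge3$ and $m\le\lceil l_{g+1}/2\rceil$. As $L_g\le Cl_{g+1}$, doubling extends (5.5) to $1\le m\le30L_g$. Enlarging $C$ includes $g<3$.

Define

$$n(g,t)=\min\big\{10^hm^2\,20^{|g-h|}\max(1,t/m)^3\ :\ h\ge0,\ l_h\le m\le L_h\big\},$$

where $h,m$ are integers. This function is nondecreasing in $t$ and satisfies (N1).

To prove (N2), let $m_h(x)$ be the largest $m\in[l_h,L_h]$ with $10^hm^2\le x$, or $0$ if there is none. If $h_*$ is the last index with $m_{h_*}(x)\ne0$, then (5.4) gives $m_h(x)\le m_{h_*}(x)+C(h_*-h)$ for $h\le h_*$. Therefore

$$\sum_h10^hm_h(x)^2\le Cx\qquad(x>0).$$

If $n(g,t)\le N$, then $t\le2^{i+1}m_h(N20^{-|g-h|}8^{-i})$ for some $h,i\ge0$. Summing over $d=g-h$ and $i$ gives

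$$\sum_g10^gt_g(N)^2\le\sum_{d\in\mathbb Z}\sum_{i\ge0}10^{|d|}4^{i+1}\cdot CN20^{-|d|}8^{-i}\le CN.$$

This proves (N2). We also need three estimates for $w(g,t)=\beta(n(g,t))$:

* **(a)** $w(g,t)\le\beta(10^g)\le e^{l_g}\delta_g$ for all $t$.
* **(b)** $\delta_g\le Cw(g,t)$ for $t\le l_g$.
* **(c)** $\beta(10^gt^2)\le Cw(g,t)$ for $l_g\le t\le60\max_{|h-g|\le2}L_h$.

Estimate (a) holds because $n(g,t)\ge10^g$. Estimate (b) follows from $n(g,t)\le10^gl_g^2$ and (5.4). For (c), put $m=\min(t,\max(l_g,\dots,l_{g+3}))$. Then $m\le t\le Cm$ by (5.4), and $m\in[l_h,L_h]$ for some $g\le h\le g+2$. Hence $n(g,t)\le C10^gt^2$.

For $g\ge1$ we have $\|P_gT\|\le\delta_{g-1}\le Cw(g,1)$. So the series $uT$ is admissible.

**Step 4: a series on $Z$.** Let $f,\tilde f$ be the Taylor polynomials of degree $L_g$ of $e^{\tau_gu/10}$ and $e^{-\tau_gu/10}$. The matrix from Whitehead's lemma,

$$\begin{pmatrix}f(2-f\tilde f)&f\tilde f-1\\1-f\tilde f&\tilde f\end{pmatrix},$$

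has determinant $1$ and is congruent to $\operatorname{diag}(f,\tilde f)$ modulo $u^{L_g+1}$.

Identify $Z_g\oplus Z_{g+1}$ with $11$ copies of $Z_g$, numbered $0,\dots,10$. Let this matrix act on copies $0$ and $i$, and multiply the results over $i=1,\dots,10$. We obtain a polynomial $G_g$ with

$$G_g\equiv e^{\tau_gu}1_{Z_g}\oplus e^{-\tau_gu/10}1_{Z_{g+1}}\pmod{u^{L_g+1}}.$$

Both $G_g$ and $G_g^{-1}$ are polynomials of degree at most $30L_g$. By (5.5), for $1\le k\le30L_g$ their $k$th coefficients have norm at most

$$C(3|\tau_g|)^k/k!\le\big(C\beta(10^gk^2)\big)^k.$$

Define on $Z$

$$\theta=(G_0\oplus G_2\oplus\cdots)(1_{Z_0}\oplus G_1\oplus G_3\oplus\cdots).$$

We regard series on $Z$ as series on $H$ by extending them by zero. The series $\theta^{\pm1}$ have bandwidth $2$, and their $g$th block rows have degree at most $60\max_{|h-g|\le2}L_h$. The function $10^gt^2$ also satisfies (N1), so the coefficient bound above is preserved under products. By (c), therefore,

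$$\|P_g(\theta^{\pm1})_k\|\le(Cw(g,k))^k\qquad(k>l_g).\tag{5.6}$$

In low degrees the factors nearly cancel. We have $L_{g-1},L_g\ge l_g$ and $\tau_g-\tau_{g-1}/10=\delta_g\kappa_g$, with the terms of index $-1$ omitted when $g=0$. So the $g$th row of $\theta^{\pm1}$ is congruent to $e^{\pm\delta_g\kappa_gu}1_{Z_g}$ modulo $u^{l_g+1}$. Hence

$$\|P_g(\theta^{\pm1})_k\|\le(C\delta_g)^k\qquad(1\le k\le l_g).\tag{5.7}$$

By (b), $\theta$ and $\theta^{-1}$ are admissible. Moreover, (5.6) with (a), and (5.7) with (b), give

$$\|P_g\theta_k\|\le C^k\delta_g\,w(g,k)^{k-1}\qquad(k\ge1).$$

Thus $\theta=1_Z+u\delta\psi$, where $\psi$ is admissible and $\psi_0=\kappa$.

**Step 5: the series on $H$.** Put

$$\Theta=(1+uT\psi S)(1+uTN_1)\cdots(1+uTN_r).$$

By (5.1), the first factor has inverse $1-uT\psi\theta^{-1}S$. The other factors have inverses $1-uTN_i$. So $\Theta$ and $\Theta^{-1}$ are admissible.

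Finally, $(1+uT\Phi)(1+uT\Psi)=1+uT(\Phi+\Psi+\Phi\,uT\,\Psi)$. Hence $\Theta=1+uTK$ with $K$ admissible, and $K_0=\kappa S+\sum N_i=1$. Proposition 4.1 applies. ∎

## 6. Removing the null summand

**Proposition 6.1.** *Let $a,b$ be doubling. If a compact operator $T$ on an infinite-dimensional space satisfies $(*_{ab})$, then $T\in[\langle a\rangle,\langle b\rangle]_1$.*

*Proof.* A finite-rank $T$ is unitarily equivalent to $T\oplus0$, so assume that $T$ has infinite rank. The hypothesis and conclusion are invariant under similarity.

**Step 1: a similarity.** We first arrange the following property.

> **(P)** For every finite-dimensional $M$, zero is an interior point of the numerical range of the compression of $T$ to $M^\perp$.

Inductively choose unit vectors $x_i$ with $Tx_i\ne0$, put $y_i=Tx_i/\|Tx_i\|$, and choose unit vectors $e_i\perp x_i,y_i$. Require $X_i=\operatorname{span}(x_i,y_i,e_i)$ to be orthogonal to $X_k+TX_k+T^*X_k$ for all $k<i$. This is possible because $T$ has infinite rank. By compactness, once $x_i$ is chosen we can make $\|Te_i\|+\|T^*e_i\|$ as small as we wish.

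The operator $N=\sum_i\langle\cdot,e_i\rangle x_i$ has square zero, so $\tilde T=(1-N)T(1+N)$ is similar to $T$. Its compression to $\operatorname{span}(y_i,e_i)$ is as close as we wish to

$$\begin{pmatrix}\langle Ty_i,y_i\rangle&\|Tx_i\|\\0&0\end{pmatrix}.$$

The numerical range of this matrix is a nondegenerate elliptical disc with a focus at zero. So we may assume that zero is interior to the numerical range of each of these compressions.

Also $\tilde TX_i\perp X_k$ for $i\ne k$. Thus, for every $|\zeta|=1$, the form $\operatorname{Re}\zeta\langle\tilde T\xi,\xi\rangle$ is positive definite on an infinite-dimensional subspace. This subspace meets $M^\perp$ nontrivially. Convexity of numerical ranges now gives (P). Replace $T$ by $\tilde T$.

**Step 2: a compression with a large null space.** Fix a decreasing positive sequence $\varepsilon_i$ with

$$4\sum_{i>j}\varepsilon_i\le s_{9j+1}(T)\qquad(j\ge1).\tag{6.1}$$

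Step 3 imposes a further smallness condition, which depends only on $a$ and $b$.

We construct mutually orthogonal spaces $Y_i\oplus\mathbb Cz_i$, with $1\le\dim Y_i\le3$ and $\|z_i\|=1$, such that

* $T$ and $T^*$ have norm at most $\varepsilon_i$ on $Y_i\oplus\mathbb Cz_i$;
* $Tz_i,T^*z_i\in Y_i$;
* the compression of $T$ to $Y_i$ has trace zero.

Choose a finite-dimensional $M$ containing the earlier spaces, such that $T$ and $T^*$ have norm at most $\varepsilon_i$ on $M^\perp$. By (P) there is a finite-dimensional $M'\perp M$ on which the numerical range of $T$ contains a disc $|\lambda|\le\rho$ with $\rho>0$. Choose a finite-dimensional $M''\supset M+M'$ with $\|T|_{M''^\perp}\|\le\rho/2$.

By (P) there is a unit vector $z_i\perp M''+TM''+T^*M''$ with $\langle Tz_i,z_i\rangle=0$. The space $Y_i'=\operatorname{span}(Tz_i,T^*z_i)$ is orthogonal to $z_i$ and to $M''$. The compression of $T$ to $Y_i'$ has a trace $\lambda$ with $|\lambda|\le\rho$. Choose a unit vector $v\in M'$ with $\langle Tv,v\rangle=-\lambda$, and put $Y_i=Y_i'\oplus\mathbb Cv$. This completes the construction.

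Let $Q_j$ project onto the sum of the first $j$ spaces $Y_i\oplus\mathbb Cz_i$, and let $Q$ project onto the sum of all of them. We show that $T'=Q^\perp TQ^\perp$ satisfies $(*_{ab})$. Given $F'$ of rank at most $j$, put

$$F=F'+T-Q_j^\perp TQ_j^\perp.$$

Then $\operatorname{rank}F\le9j$ and $\operatorname{Tr}F=\operatorname{Tr}F'$. By (6.1),

$$\|T-F\|\le\|T'-F'\|+2\sum_{i>j}\varepsilon_i\le\|T'-F'\|+\tfrac12\|T-F\|.$$

So $\|T-F\|\le2\|T'-F'\|$, and $(*_{ab})$ passes to $T'$.

Put $Y=\bigoplus Y_i$. The vectors $z_i$ span a reducing null space for the compression of $T$ to $Y^\perp$. This compression is therefore unitarily equivalent to $T'\oplus0$. By Proposition 5.1 it equals $[A',B']$ with $A'\in\langle a\rangle$ and $B'\in\langle b\rangle$. Rescaling the factors, we may assume $s(A')\le a$.

**Step 3: the remaining rows and columns.** A traceless matrix has zero diagonal in some orthonormal basis. Listing such bases for $Y_1,Y_2,\dots$ gives an orthonormal basis $(f_k)$ of $Y$ with

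$$\langle Tf_k,f_k\rangle=0,\qquad\|Tf_k\|,\|T^*f_k\|\le\varepsilon_{\lceil k/3\rceil}.$$

The numbers $r_k=(2+1/k)a_k$ decrease strictly. Lemma 2.2, applied to $2A'/r_k$, gives $\alpha_k$ with $|\alpha_k|=r_k$ and

$$\|(A'-\alpha_k)^{-1}\|\le2r_k^{-1}(1+a_1/a_k)^k.$$

Define $A=A'\oplus\operatorname{diag}(\alpha_k)$ on $Y^\perp\oplus Y$. Then $A\in\langle a\rangle$.

Let $p_k$ project onto $\mathbb Cf_k$, and let $\Pi_k$ project onto $Y^\perp\oplus\operatorname{span}(f_1,\dots,f_{k-1})$. On $\Pi_kH$, the operator $A-\alpha_k$ has an inverse $R_k$. Its norm is bounded by a number $\Gamma_k$ depending only on $a$ and $k$. We could therefore require in advance that $2\Gamma_k\varepsilon_{\lceil k/3\rceil}\le2^{-k}b_k$. Put

$$B=(B'\oplus0)+\sum_k\big(R_k\Pi_kTp_k-p_kTR_k\Pi_k\big).$$

The $k$th term has rank at most $2$ and norm at most $2^{-k}b_k$, so $B\in\langle b\rangle$. Finally,

$$[A,B]=\Pi_1T\Pi_1+\sum_k(\Pi_kTp_k+p_kT\Pi_k)=T.\qquad∎$$

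## 7. Proof of Theorem A

The implication (1)⇒(2) follows from Lemma 2.1(a) and Proposition 3.1. The implication (2)⇒(1) follows from Lemma 2.1(b) and Proposition 6.1. It remains to compare (2) and (3).

If $\operatorname{rank}F\le j$, then $s_{j+1}\le\|T-F\|$, and

$$|\operatorname{Tr}F-j\mu_j|\le2j\|F-T_j\|\le4j\|T-F\|.$$

So, for $T\in\langle\beta\rangle$, condition $(*_\beta)$ is equivalent to

$$|\mu_j|\le C\big(m\beta_{jm^2}+e^ms_{j+1}\big)\qquad(j,m\ge1).\tag{7.1}$$

We also have

$$|i\mu_i-j\mu_j|\le(i-j)s_{j+1}\qquad(j\le i).\tag{7.2}$$

**(3)⇒(2).** Choose a doubling $\beta$ with $T\oplus\Lambda(T)\in\langle\beta\rangle\subset IJ$. To prove (7.1) we may assume $|\mu_j|>4e^ms_{j+1}$. For $j\le i<2j$, (7.2) gives $|\mu_i|\ge|\mu_j|/4$, and hence $\ell_i\ge m$. So $\Lambda(T)$ has at least $jm^2$ entries of size at least $|\mu_j|/(4m)$. This gives (7.1).

**(2)⇒(3).** First, there is $C_1$ such that

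$$|\mu_j|\le C_1m\,\beta(jm^2)\qquad\text{for real }m\text{ with }1\le m\le\ell_j.\tag{7.3}$$

For bounded $m$ this follows from the case $m=1$ of (7.1). For large $m\le\ell_j$ we have $e^ms_{j+1}\le2|\mu_j|$. Apply (7.1) with $\lceil m/2\rceil$ and absorb its last term into the left side.

Fix $N$, and put $w=2C_1\beta_N$ and $m_j=\min(\ell_j,|\mu_j|/w)$. At most $m_j^2$ entries of $\Lambda(T)$ with first index $j$ exceed $w$, and none do if $m_j<1$. If $m_j\ge1$, then (7.3) gives $jm_j^2<N$. Hence the indices with $m_j<2$ contribute at most $4N$ entries. The indices with $m_j\ge2$ are of two kinds.

*Indices with $m_j=\ell_j$.* Let $i$ be the last one. By (7.2), $\ell_j\le\ell_i+1+\log(i/j)$ for $j\le i$. These indices contribute at most $Ci\ell_i^2\le CN$ entries.

*Indices with $m_j=|\mu_j|/w$.* Let $i$ be the first one. Since $\ell_i\ge2$, we have $s_{i+1}\le|\mu_i|/\ell_i\le w$. By (7.2), $m_j\le(i/j)m_i+1$ for $i\le j<N$. These indices contribute at most $4im_i^2+2N\le6N$ entries.

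Thus at most $CN$ entries of $\Lambda(T)$ exceed $2C_1\beta_N$. Therefore $\Lambda(T)\in\langle\beta\rangle$. ∎

## 8. Consequences

**Proof of Corollary B.** We have $S_pS_q=S_r$ and

$$\|\Lambda(T)\|_r^r=\sum_j|\mu_j|^r\sum_{k\le\ell_j^2}k^{-r/2}.$$

The inner sum is comparable to $\ell_j^{2-r}$ for $r<2$, and to $\log(1+\ell_j)$ for $r=2$. For $r>2$ it is bounded, and Hardy's inequality gives $\mu\in\ell^r$.

Let $r<1$. Since $j\mu_j\to\operatorname{Tr}T$, convergence forces $\operatorname{Tr}T=0$. Conversely, suppose the trace is zero. Fix $\sigma\in(r,1)$ and put $h_j=(j^{-1}\sum_{i>j}s_i^\sigma)^{1/\sigma}$. Then $|\mu_j|\le s_{j+1}^{1-\sigma}h_j^\sigma$. The inequality $x^r\log^{2-r}(e+x)\le C(1+x^{r/\sigma})$ gives

$$|\mu_j|^r\ell_j^{2-r}\le C(s_{j+1}^r+h_j^r).$$

Since $r/\sigma<1$, dyadic summation gives

$$\sum_jh_j^r\le\sum_g2^g\sum_{k\ge g}2^{(k-g)r/\sigma}s_{2^k}^r\le C\sum_k2^ks_{2^k}^r<\infty.\qquad∎$$

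**Proof of Corollary C.** Let $X$ be a finite sum of compact operators satisfying $(*_\beta)$, and let $F$ be the sum of their rank-$j$ Schmidt truncations. Then $\operatorname{rank}F\le Cj$ and $\|X-F\|\le C\beta_j$. By (7.1), $|\operatorname{Tr}F|\le Cj\beta_j$. Comparing $F$ with $X_j$ gives

$$|\mu_j(X)|\le C\beta_j.\tag{8.1}$$

Let $T\in[I,J]$. By Theorem A it is such a sum, for a single doubling $\beta$ with $\langle\beta\rangle\subset IJ$. On $H\cong\ell^2\oplus\ell^2$ put

$$N=M\begin{pmatrix}0&\operatorname{diag}\beta\\0&0\end{pmatrix}.$$

Then $\mu_j(N)=0$, so $N\in[I,J]_1$. For a large constant $M$,

$$s_j(T+N)\ge M\beta_{2j}-s_j(T)\ge\beta_j.$$

By (8.1), $|\mu_j(T+N)|\le Cs_{j+1}(T+N)$. So $T+N$ satisfies (7.1) and lies in $[I,J]_1$. Hence $T=(T+N)-N\in[I,J]_2$. ∎

**Proof of Corollary D.** Put $\lambda_n=n^{-1}\log\log(n+e^e)$. If $s_n(A)s_n(B)=o(\lambda_n)$, this product has a doubling majorant $\beta_n=o(\lambda_n)$, because $K(H)$ is a doubling ideal. By Lemma 2.1 and Proposition 3.1, $T=[A,B]$ satisfies (7.1).

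For large $j$ take $m=\lfloor\log\log j\rfloor$. Then $jm\beta_{jm^2}\to0$, while $j\mu_j\to\operatorname{Tr}T$. If the trace were nonzero, (7.1) would give $s_{j+1}\ge c/(j\log j)$ for some $c>0$ and all large $j$. This contradicts $T\in S_1$.

For sharpness, take $T=\operatorname{diag}\big(1/(j\log^2(j+1))\big)$, so that $|\mu_j|\le C/j$. If $m\le2\log\log(j+e^e)$, then $m\lambda_{jm^2}\ge1/(2j)$. Otherwise $e^ms_{j+1}\ge c/j$. Thus (7.1) holds with $\beta=\lambda$, and Proposition 6.1 applies with $a=b=\sqrt\lambda$. ∎

**The examples in the introduction.** In all three, $\mu_j\asymp1/j$, while $\ell_j\asymp\log(j+1)$, $\ell_j\asymp j$ and $\ell_j=\infty$, respectively. The number of entries of $\Lambda(T)$ exceeding a small $w$ is then comparable to $w^{-1}\log(1/w)$, $w^{-3/2}$ and $w^{-2}$. This gives the stated rates.

**Two Hilbert–Schmidt commutators are sometimes needed.** Let $d_n$ be decreasing and equal to $(n\log^2n\,(\log\log n)^2)^{-1}$ for large $n$. Put $T=\operatorname{diag}(-\sum d_n,d_1,d_2,\dots)$. By Weiss's theorem [W], such an operator lies in $[S_2,S_2]$ if and only if $\sum d_n\log n<\infty$, which holds here. But $|\mu_j|\ell_j\asymp(j\log j\log\log j)^{-1}$. So $T$ is a sum of two commutators of Hilbert–Schmidt operators and is not a single one.

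**The weak endpoint.** If $s_n(T)=O(n^{-1/2})$, then $|\mu_j|\le Cj^{-1/2}$, so (7.1) holds with $\beta_n=n^{-1/2}$. Every such $T$ is therefore a commutator of two operators with singular values $O(n^{-1/4})$.
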